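\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Oh}[1]{\mathcal{O}\!\left(#1\right)}
\newcommand{\occ}{\mathrm{occ}}
\newcommand{\play}{\mathsf{play}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\bos}{{\vdash}}
\newcommand{\eos}{{\dashv}}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title{Extraction and Approximate Pattern Matching in Attractor Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Collections of similar genomes compress very well with LZ77, but the data structures that search them quickly can be larger than the parse by a logarithmic factor. Gagie, Gawrychowski, Hoobin and Puglisi (2011) showed how to store a string $s$ of length $n$ with $z$ LZ77 phrases in $\Oh{z\log n}$ words so that the text around any phrase boundary can be extracted in linear time. They find the approximate matches of a pattern by scanning around all $z$ boundaries. In this paper we remove both the logarithmic factor in the space and the scan. Given any string attractor of size $\gamma$, such as the $z$ phrase boundaries, we store $s$ in $\Oh{\gamma}$ words so that $\ell$ characters around any attractor position can be extracted in $\Oh{\ell\polylog n}$ time. In the same space, given a pattern of length $m$ and an edit distance $k$, we can find a match or report that there is none in $m\log^{\Oh{k+1}}n$ time. In $\Oh{z}$ words, or in space proportional to any bidirectional macro scheme, we can also report all the matches in output-sensitive time.
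\end{abstract}

\section{Introduction}\label{sec:intro}

A database of genomes from one species is mostly made of copies, and its LZ77 parse is tiny compared with its length. We would like to keep such a database in about as much space as the parse and still search it. The searches must tolerate errors, because sequencing makes mistakes and individuals differ.

Gagie, Gawrychowski, Hoobin and Puglisi~\cite{GGHP} observed that this does not need general random access. Every substring has an occurrence at a phrase boundary, so it is enough to extract quickly from those \emph{bookmarks}. For a string $s$ of length $n$ with $z$ phrases, their block graph takes $\Oh{z\log n}$ words and extracts from bookmarks in linear time. It finds the $\occ$ substrings within edit distance $k$ of a pattern of length $m$ in $\Oh{z\min(mk+m,k^4+m)+\occ}$ time. The block graph led to block trees~\cite{BT}, and bookmarks were later added to grammars in little extra space~\cite{CGW}. However, the smallest grammar can be larger than the parse by a factor of $\Omega(\log n/\log\log n)$~\cite{Cha}.

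Kempa and Prezza~\cite{KP} isolated the property of phrase boundaries that matters here. A set $\Gamma$ of positions is an \emph{attractor} of $s$ if every substring has an occurrence containing a position of $\Gamma$. The LZ77 parse, every grammar, the run-length BWT and every bidirectional macro scheme give attractors of proportional size. The smallest attractor can be asymptotically smaller than all of them~\cite{Ban}. For an attractor of size $\gamma$ there are fast indexes of $\Oh{\gamma\log(n/\gamma)}$ words~\cite{CEKNP}. The measure $\gamma$ in this bound was later replaced by the substring complexity $\delta\le\gamma$~\cite{KNP,KNO,KK23}. The resulting bounds are never below $\Omega(z)$ and can exceed $z$ by a logarithmic factor. Kreft and Navarro's index~\cite{KN} takes $\Oh{z}$ words, but its query time grows with the nesting depth of the parse, which can be polynomial. The $r$-index~\cite{GNP} is proportional to the run-length BWT, which can also be asymptotically larger than the parse. Whether $\Oh{\gamma}$ words even suffice to identify $s$ is a question raised in~\cite{KP,Nav}. Shibata and Bannai~\cite{SB} answer its analogue for a larger measure.

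For approximate matching, Charalampopoulos, Kociumaka and Wellnitz~\cite{CKW} search a grammar in time proportional to its size times a polynomial in $k$ and $\log n$. To avoid reading the whole representation we need an index. The errata trees of Cole, Gottlieb and Lewenstein~\cite{CGL} answer queries in $\Oh{m+\occ}+\log^{\Oh{k}}n$ time for constant $k$ and take $n\log^{\Oh{k}}n$ words. Their space has been reduced~\cite{CLSTW,KR} and they have been adapted to repetitive texts~\cite{GHPT}. For mismatches, Bibbens, Borevitz and McCauley~\cite{BBM} recently used function inversion to reach $\Oh{n}$ words, and even sublinear space in addition to the text. Some strong dependence on $k$ is unavoidable under the strong exponential time hypothesis~\cite{CFS}.

\paragraph{Our Contribution.}
We show that bookmarks cost a constant number of words each, with nothing else to store. Given any attractor of size $\gamma$, we store $s$ in $\Oh{\gamma}$ words and extract $\ell$ characters around any attractor position in $\Oh{\ell\polylog n}$ time (Theorem~\ref{thm:extract}). In the same space we find an approximate match, or report that there is none, in $m\log^{\Oh{k+1}}n$ time (Theorem~\ref{thm:search}). One data structure serves all $m$ and $k$. With $\Oh{z}$ words we also report all the matches (Theorem~\ref{thm:all}). The time bounds are worst-case and the answers are always correct. The space is optimal in terms of $\gamma$ when $\gamma\le n^{1-\epsilon}$, since each of the $\binom{n}{\gamma-1}$ binary strings with $\gamma-1$ ones has an attractor of size at most $\gamma$.

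Like the block graph, our structure has $\Oh{\log n}$ levels of overlapping strings and $\Oh{\gamma}$ strings per level. The difficulty is that we can afford only a constant number of \emph{bits} per string on average, so we cannot store pointers. Each string is made from two shorter ones that overlap. We draw it as a point, whose row is the colexicographic position of the left part and whose column is the lexicographic position of the right part, and we store the points as a quadtree. Each nonempty cell is witnessed by an attractor position. The cells charged to a position measure how much rarer the text beside it becomes at that level, and these charges telescope over the levels.

Several ingredients are borrowed. The levels come from parsing at random local minima, as in~\cite{CEKNP}. Naming strings by colexicographic rank follows succinct de Bruijn graphs~\cite{BOSS}, and quadtrees are known to compress clustered points~\cite{quad}. Sorting implicit sets by function inversion is due to Aronov et al.~\cite{ACDI}, and applying it to errata trees is due to Bibbens et al.~\cite{BBM}. The marks in Section~\ref{sec:search} adapt ideas from synchronizing sets~\cite{KK19} and from~\cite{CKW,KR}.

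We do not obtain fast access to arbitrary positions in $\Oh{z}$ words, which remains a major open problem~\cite{BG}. Our polylogarithmic factors are large, and we have not implemented the structure.

In Section~\ref{sec:blocks} we describe the levels and how to extract from them. In Section~\ref{sec:representation} we show how to represent a level, and in Section~\ref{sec:size} we bound the total size. In Section~\ref{sec:search} we add approximate pattern matching. We use a RAM with $\Theta(\log n)$-bit words in which a character fits in a word. Space bounds do not include the working memory of a query.

\section{Blocks, moves and jumps}\label{sec:blocks}

Positions start at $0$, and $S[i..j)$ is the fragment of $S$ from $i$ up to but excluding $j$. \emph{Colex} order is the lexicographic order of the reversed strings. We call an operation \emph{fast} if it takes $\polylog n$ time. We describe extraction to the right of the positions in $\Gamma$. A second copy of the structure, for the reverse of $s$, handles the left.

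Let $\bos$ and $\eos$ be two new characters, the \emph{sentinels}. For each $i\in\Gamma\cup\{0\}$ we form the \emph{piece} $\bos\, s[i..n)\,\eos$, so our task is to print prefixes of pieces. The \emph{posts} are the first and last positions of every piece and, in the piece for $i=0$, the positions of $\Gamma$. There are $t=\Oh{\gamma}$ posts, and every nonempty string that occurs in a piece has an occurrence containing a post. All the strings in Sections~\ref{sec:blocks} to~\ref{sec:size} occur in pieces.

\paragraph{Blocks.}
The \emph{blocks} of level $0$ are the characters of $s$. Suppose we have defined the blocks of level $h$ and none is a proper substring of another. Then their occurrences in a piece have the same order by starts as by ends. When we count the blocks in a string we count occurrences. A \emph{$j$-gram} is a string that begins and ends with a block and contains exactly $j$ blocks. We order the distinct $2$-grams uniformly at random. A $4$-gram is a block of level $h+1$ if its three $2$-grams $g_1,g_2,g_3$, from left to right, satisfy $g_1>g_2\le g_3$. No $4$-gram properly contains another, so we can continue.

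\begin{lemma}\label{lem:blocks}
A string with $j$ blocks of level $h$ has at most $\max(0,\lceil (j-3)/2\rceil)$ blocks of level $h+1$. Every position lies in at most three blocks of each level.
\end{lemma}

\begin{proof}
Two $4$-grams starting at consecutive blocks cannot both be selected, since one needs $g_2\le g_3$ and the other needs $g_2>g_3$. This proves the first claim. A position in at most three blocks lies in at most six $4$-grams. These are consecutive, so at most three are selected.
\end{proof}

In particular, there are no blocks at level $H=\lceil\log n\rceil$.

\paragraph{Moves.}
A \emph{stop} of level $h$ in a piece $S$ is an index $r$ such that $S[0..r)$ is $\bos$, ends with a block, or is all of $S$. The \emph{context} at a stop $r<|S|$ is the shortest suffix of $S[0..r)$ with four blocks, or $S[0..r)$ if there is no such suffix. The \emph{move} at $r$ is the context extended up to the next stop. Being a block is a property of a string and not of an occurrence, so the following facts hold at each level.
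\begin{enumerate}
\item[(P1)] Every occurrence of a context or a move is the context or the move at some stop.
\item[(P2)] No context is a proper suffix of another, and no move is a proper suffix of another. If a move is a proper prefix of another move, then they start with $\bos$ and have different contexts.
\item[(P3)] Every position lies in $\Oh{1}$ moves. Hence there are $\Oh{t}$ distinct moves.
\end{enumerate}
We name a context by its colex rank. The \emph{choice} of a move is its lexicographic rank among the moves with the same context. Our basic operation is $\play_h(v,j)$. It prints the characters that the move with context $v$ and choice $j$ adds to $v$, and it returns that move's colex rank among all the moves of level $h$.

At level $0$ a move adds one character, and we store all the answers in $\Oh{t}$ words. At level $H$ the only context is $\bos$ and the moves are the pieces, so we store the choice of each piece. It remains to implement $\play_{h+1}$ with $\play_h$. We call the objects of level $h$ \emph{old} and those of level $h+1$ \emph{new}. Every new stop is an old stop.

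\paragraph{Jumps.}
The \emph{trail} at an old stop $r<|S|$ is the shortest suffix of $S[0..r)$ with four new blocks, or $S[0..r)$ if there is none. It is the prefix, up to $r$, of the new move in progress, and it ends with the old context at $r$. As with contexts, every occurrence of a trail is the trail at a stop, and no trail is a proper suffix of another.

An old move is a \emph{loop} if it is a $5$-gram whose four $2$-grams are equal. A loop leads from a context back to the same context, each context has at most one loop, and a loop never ends at a new stop.

A new move extends its context by a sequence of old moves. We cut this sequence after each move that is not a loop. Each part consists of $e\ge0$ loops followed by a move $y$ that is not a loop. The prefix of the new move up to the end of such a part is a \emph{jump}. We write it as $(x,e,y)$, where its \emph{head} $x$ is the trail at the start of the part. We write $x'$ for the trail after the $e$ loops. The jump, as a string, determines $x$, $e$ and $y$.

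Every jump is either a new move or the head of further jumps. The jumps therefore form a forest whose roots are the new contexts and whose leaves are the new moves. No child of a head is a prefix of another. We sort the children lexicographically, which puts the leaves below each root in order of choice. To run $\play_{h+1}(x,j)$, we repeat the following steps.
\begin{enumerate}
\item Find the child $(x,e,y)$ of $x$ that is, or lies above, the $j$th leaf below $x$. Subtract from $j$ the number of leaves that belong to earlier children.
\item With the old context of $x$, call $\play_h$ $e$ times for the loop and once for $y$. The last call returns the colex rank of $y$.
\item From that rank, compute the colex rank of the jump. If the jump is a new move, return its rank among the new moves. Otherwise it becomes the head $x$.
\end{enumerate}

\begin{lemma}\label{lem:time}
If these steps are fast apart from the recursive calls, then we can print the first $\ell$ characters of any piece in $\Oh{\ell\polylog n}$ time.
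\end{lemma}

\begin{proof}
We call $\play_H$ and stop after $\ell$ characters. Every completed call prints a character, so we make at most $\ell+1$ calls at each level. Every iteration makes at least one call.
\end{proof}

\section{Efficient representation of the levels}\label{sec:representation}

We need three general tools. The first is standard: we write Elias codes and store a pointer and a prefix sum after every $\lceil\log n\rceil$ entries.

\begin{lemma}\label{lem:seq}
A sequence of nonnegative integers $a_i$ with sum $n^{\Oh{1}}$ can be stored in $\Oh{\log n+\sum_i\log(a_i+2)}$ bits with fast access and fast prefix sums.
\end{lemma}

The second is function inversion, due to Hellman~\cite{Hel} and Fiat and Naor~\cite{FN}. We need all the preimages and no additive space, so we include a proof, using Oechslin's form of the chains~\cite{Oec}.

\begin{lemma}\label{lem:invert}
Let $\rho=n^{\Oh{1}}$ be prime and let $g:\mathbb{Z}_\rho\to\mathbb{Z}_\rho$ have at most $\beta$ preimages for each value. For any integer $\theta\ge1$ we can store $\Oh{(\rho\log\rho)/\theta}$ words, possibly none, so that the preimages of any value can be listed with $(\beta\theta\log\rho)^{\Oh{1}}$ operations and evaluations of $g$.
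\end{lemma}

\begin{proof}
If $\rho<8\beta\theta^2$, we store nothing and evaluate $g$ everywhere. Otherwise let $\mu=\lfloor\rho/(8\beta\theta)\rfloor\ge\theta$. A \emph{table} has independent random affine maps $\phi_1,\dots,\phi_\theta$ of $\mathbb{Z}_\rho$ and $\mu$ chains with distinct starting values. In step $i$, a chain with value $y$ visits $\phi_i(y)$ and takes the value $g(\phi_i(y))$. We store the first and last values of each chain whose last value is unique. Given $y$, we guess the step after which a chain has value $y$, run to the end, and replay the stored chain with that last value, if there is one. This finds every preimage of $y$ that a stored chain visits.

Fix a point, a chain and a step $i$. The chain visits the point in step $i$ with probability $1/\rho$. By pairwise independence, this happens and the chain first meets a given other chain in a given step with probability at most $\beta/\rho^2$. It happens and a given chain visits the point in a given earlier step with probability $1/\rho^2$. So, with probability at least $(1-2\mu\theta\beta/\rho)/\rho\ge3/(4\rho)$, this chain is stored and makes the only earliest visit to the point. These $\mu\theta$ events are disjoint, so the table covers the point with probability $\Omega(1/\beta)$. Hence $\Oh{\beta\log\rho}$ tables of $\Oh{\mu}$ words each cover all the points with probability at least $1/2$.
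\end{proof}

\begin{lemma}[cf.~\cite{ACDI}]\label{lem:sort}
Given $N=n^{\Oh{1}}$ numbered items and a total order with fast comparisons, we can store $\Oh{N}$ bits so that finding the rank of an item, or the item with a given rank, is fast.
\end{lemma}

\begin{proof}
We store every $\lceil\log n\rceil$th item in sorted order. Binary search maps each item to a bucket of at most $\lceil\log n\rceil$ items. We extend this map by the identity to a domain of prime size $\Oh{N}$ and apply Lemma~\ref{lem:invert} with $\theta=\lceil\log n\rceil^2$. A query lists and sorts one bucket.
\end{proof}

\paragraph{Coordinates.}
Fix a level $h$. The \emph{window} of a post $q$ extends from $q$ in each direction until it contains seven new blocks entirely on that side of $q$ or reaches the end of the piece. It contains every new move that contains $q$.

An occurrence of an old block is \emph{regular} if the $2$-grams ending and starting with it both exist and are equal. The other occurrences are \emph{irregular}. For the next definitions we also treat the sentinels as irregular blocks. Let $J_h(q)$ be one plus the number of irregular blocks in the window of $q$.

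The \emph{references} of $q$ are the old blocks in its window, together with every maximal stretch of regular blocks that has a member in the window and the two blocks bordering that stretch. A reference that is $d$ blocks from the nearest irregular block has \emph{weight} $16/(d+1)^2$. We count references of different posts separately. Their total weight is $W_h=\Oh{\sum_qJ_h(q)}$.

For a string $u$, let $\nu^-(u)$ be the total weight of the references at whose end an occurrence of $u$ ends. Let $\nu^+(u)$ be the total weight of those at whose start an occurrence of $u$ starts. If we sort the references in colex order of the prefixes ending with them, those counted by $\nu^-(u)$ form an interval. If we sort them in lexicographic order of the suffixes starting with them, so do those counted by $\nu^+(u)$.

Let $v$ be an old context. The \emph{row} of a trail ending with $v$ is the weight that precedes the trail's interval within the interval of $v$, in the first order, rounded down. The \emph{column} of a move with context $v$ is defined in the same way in the second order.

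If the move into or out of a stop is not a loop, then the context there contains an irregular block. Every new move has an occurrence in a window. It follows that every jump $(x,e,y)$ has $\nu^-(x),\nu^-(x'),\nu^+(y)\ge1$. Within a context, therefore, distinct heads have distinct rows, and so do distinct trails $x'$. Distinct moves other than the loop have distinct columns. Rows increase in colex order and columns in lexicographic order.

\paragraph{What we store.}
We use Lemma~\ref{lem:seq} for everything below, taking the old contexts $v$ in colex order. There are two main lists.

The \emph{exit list} of $v$ has a point $(\text{row of }x',\text{ column of }y)$ for each jump whose move $y$ has context $v$. We interleave the bits of the two coordinates, sort the resulting codes, and store their differences. For each power of two $c<\max(\nu^-(v),\nu^+(v))$, an \emph{exit cell} is an aligned $c\times c$ square that contains a point.

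The \emph{entry list} of $v$ has a group for each value of $e$ in these jumps. The group holds the rows of their distinct heads $x$, sorted and stored as differences. For each power of two $c<\nu^-(v)$, an \emph{entry cell} is a value of $e$ together with an aligned strip of $c$ rows that contains a member of its group.

In either list, a point costs $\Oh{1}$ bits plus $\Oh{1}$ bits for each cell in which it is the first point. Let $C_h$ be the total number of exit and entry cells.

We also store the following.
\begin{itemize}
\item For each old context: the choice of its loop, the differences between the rows of its heads, the same for its trails $x'$, and the differences between the columns of its moves other than the loop.
\item The number of jumps ending with each old move, in colex order of the moves.
\item The number of children of each head, and the number of leaves that belong to each jump. The jumps are ordered here by head and then lexicographically.
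\item Flags, in colex order, telling which jumps are new moves and which heads are new contexts, and the sizes of all the groups above.
\end{itemize}
Each distinct new move occurs around a post $q$ and has $\Oh{J_h(q)}$ jumps. So, by (P3), all this takes $\Oh{\sum_qJ_h(q)}$ bits.

Finally, we store the values of $e$ for the trails $x'$ of each context, in colex order and run-length encoded. The trails that end with at least $e$ loops form an interval, and these intervals are nested. Each value therefore appears in at most two stretches. This takes $\Oh{X_h+\sum_qJ_h(q)}$ bits, where $X_h$ is the sum of $\log(e+2)$ over the distinct pairs $(v,e)$ in jumps.

\begin{lemma}\label{lem:level}
We can store level $h$ in $\Oh{C_h+X_h+\sum_qJ_h(q)}$ bits, plus $\Oh{\log n}$ bits shared by all the levels, so that Steps 1 to 3 are fast apart from the recursive calls.
\end{lemma}

\begin{proof}
Number the jumps by their places in the exit lists. Prefix sums and binary searches give a jump's context, row and column, and hence the choice of $y$, the rank of $x'$ and the value of $e$. We apply Lemma~\ref{lem:sort} to the trails $x'$, ordered by context, then $e$, then row. Appending $e$ loops preserves colex order, so the rank of $x'$ in this order is the place of $x$ in the entry lists. Thus we also get the rank of $x$.

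We can now compare jumps fast in two orders, and we apply Lemma~\ref{lem:sort} to both. The first is by head and then lexicographic. Two jumps $(x,e,y)$ and $(x,e_1,y_1)$ compare as $y$ and $y_1$ do if $e=e_1$, and as $y$ and the loop do if $e<e_1$. Step 1 is a binary search in this order, using the stored numbers of leaves.

The second order is by context, then choice of $y$, then row. By (P2), the jumps ending with $y$ are consecutive in colex order and are sorted among themselves by row. In Step 3, a prefix sum up to the colex rank of $y$ locates this group, and the second order locates the jump within it. The flags convert its rank to a rank among the heads or the new moves.

We concatenate the corresponding sequences of all the levels and record their lengths in one more sequence. The additive term of Lemma~\ref{lem:seq} is then paid only $\Oh{1}$ times.
\end{proof}

\section{Fast extraction in attractor space} \label{sec:size}

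In this section we show that the bounds of Lemma~\ref{lem:level} sum to $\Oh{\gamma\log n}$ bits in expectation. We start with $J_h$ and $X_h$.

\begin{lemma}\label{lem:J}
For every level $h$ and post $q$, the expectation of $J_h(q)^2$ is $\Oh{1}$.
\end{lemma}

\begin{proof}
Fix the old blocks. List the $2$-grams to the right of $q$ and merge equal neighbours. Apart from $\Oh{1}$ exceptions, the irregular blocks there correspond to the boundaries in this list. Every local minimum of the list under the random order gives a different new block to the right of $q$. If the window has $i$ irregular blocks on that side, then the first $i-\Oh{1}$ entries have at most seven local minima, so they include a strictly monotone stretch of length $\Omega(i)$. A given stretch of length $j$ is strictly monotone with probability at most $2/j!$. Hence the probability decays exponentially in $i$. The same argument applies on the left.
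\end{proof}

A \emph{run} of level $h$ is a maximal fragment with period $\pi$ that contains a loop adding $\pi$ characters. Its \emph{exponent} is its length divided by $\pi$. A post \emph{touches} a run if it lies in it or next to it.

Let $b_1,\dots,b_5$ be the blocks of such a loop. Since no block contains another, any old block in the run can be shifted by multiples of $\pi$, within the run, until it starts at or after $b_2$ and before $b_3$. It is then $b_2$. So the old blocks in the run are exactly the shifts of $b_2$ that fit. It follows that $\pi$ is the smallest period, that only the first and last of these blocks are irregular, and that the run contains no new block. In particular, a run belongs to only one level.

A run corresponds to a maximal sequence of loops. By (P2), the moves just before and after this sequence each differ from the loop in some character, so they contain the two characters next to the run. By (P3), a post therefore touches $\Oh{1}$ runs of each level. Let $E_h(q)$ be the largest exponent of a run of level $h$ that $q$ touches, or $1$ if there is none.

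\begin{lemma}\label{lem:E}
We have $X_h=\Oh{\sum_q(1+\log E_h(q))}$, and $\sum_{h<H}\log E_h(q)=\Oh{\log n}$ for every post $q$.
\end{lemma}

\begin{proof}
Take a pair $(v,e)$ with $e\ge1$ and a run that realizes it. The run and its two neighbouring characters have an occurrence containing a post. This post touches a run with the same $v$ and $e$, whose exponent is at least $e$. There are $\Oh{t}$ pairs with $e=0$, so the first claim follows.

For the second, exponents below $16$ contribute $\Oh{1}$ per level. A run of length $\ell$ touching $q$ has at least $(\ell-1)/2$ characters on one side of $q$. Consider the runs with exponent at least $16$ for which this is the right side, sorted by how far they extend. By the periodicity lemma~\cite{FW}, distinct runs with smallest periods $\pi$ and $\pi_1$ overlap in fewer than $\pi+\pi_1$ characters. If a run of length $\ell$ precedes one with period $\pi_1$ and exponent $E$, then $\pi_1>(\ell-1)/2-\ell/16\ge\ell/4$. The later run thus has length at least $\ell E/4\ge\ell\sqrt E$. So the exponents have product at most $n^3$, and the left side is symmetric.
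\end{proof}

To count the cells we need a measure of how common a string is. Let $f_h(u)$ be the number of posts whose windows at level $h$ contain $u$. Extending $u$ cannot increase $f_h(u)$. The next two lemmas compare $f_h$ with the weights, one in each direction.

\begin{lemma}\label{lem:shift}
Suppose $u$ occurs in the window of $q$, and $B$ is an old block in $u$ that is followed by at most five old blocks of $u$. Then $u$ has an occurrence in which $B$ is a reference of $q$ and either
\begin{enumerate}
\item[(i)] $B$ has weight at least $16/49$; or
\item[(ii)] $B$ has weight $16/(d+1)^2$ for some $d\ge7$, and the suffix of $u$ that starts $d$ blocks before $B$ exists and lies in a run.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d$ be the distance from $B$ to an irregular block in the given occurrence. If $d\le6$, then (i) holds. Otherwise the $d$ blocks on each side of $B$ lie in a run, and $u$ ends inside this run. If $u$ starts before the run, then (ii) holds. If not, we shift $u$ to the right by multiples of the period for as long as it stays in the run. Then $B$ is within six blocks of the run's last block, and (i) holds.
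\end{proof}

\begin{lemma}\label{lem:compare}
Let $Q$ be a nonempty set of posts and let $u(q)$ be a fragment for each $q\in Q$. Let $\own(q)$ be the number of $q_1\in Q$ such that an occurrence of $u(q)$ ends where $u(q_1)$ ends. Then
\[
\sum_{q\in Q}\log\frac{\nu^-(u(q))}{\own(q)}\le|Q|\log\frac{3W_h}{|Q|}\,.
\]
The same holds for starts and $\nu^+$.
\end{lemma}

\begin{proof}
For any two strings, the sets of places where they end are nested or disjoint. Among the $q$ whose ratio is at least $\lambda$, take the maximal such sets. They are disjoint, they have total weight at most $W_h$, and they contain the end of $u(q)$ for each of these $q$. So at most $W_h/\lambda$ posts have ratio at least $\lambda$. The $i$th largest ratio is therefore at most $W_h/i$, and $|Q|!\ge(|Q|/3)^{|Q|}$.
\end{proof}

We will count cells through the following lemma. It has a mirror image for columns and $\nu^+$, in which the contexts are $4$-grams.

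\begin{lemma}\label{lem:density}
Suppose each reference gives parts of its weight to some labels, at most its weight to each label and $\Oh{1}$ times its weight in all. Consider some \emph{incidences}, each with a label, a trail and a suffix $u$ of that trail. For each incidence let $N=\nu^-(u)$, and let $M>0$ be the weight given to its label by the references counted in $N$.

Count the triples formed by a power of two $c$, an aligned strip of $c$ rows of a context $v$ with $\nu^-(v)>c$, and a label, such that some incidence with $N>c$ has that label and has its trail in that strip. There are $\Oh{W_h+\sum(1+\log(N/M))}$ such triples, where the sum is over the incidences.
\end{lemma}

\begin{proof}
Each incidence pays for its own triples with $c\le(N/M)^2$. For the rest, fix $c$ and a label, and consider the incidences with that label and $c<N<M\sqrt c$. Their intervals of references are nested or disjoint, so take the maximal ones. Each lies within the interval of one context or contains every context interval that it meets. It therefore meets $\Oh{N/c}=\Oh{M/\sqrt c}$ of the strips. Summing over the maximal intervals and the labels gives $\Oh{W_h/\sqrt c}$, and summing over $c$ gives $\Oh{W_h}$.
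\end{proof}

For a post $q$ in a piece $S$, let $F_h^j(q)$ be the shortest prefix of $S[q+1..|S|)$ with $j$ blocks of level $h$, or that whole string if there is none. Put
\[
D_h^+(q)=\log\frac{f_h(F_h^1(q))}{f_h(F_{h+1}^6(q))}\ge0\,,
\]
and define $D_h^-(q)$ symmetrically from the suffixes of $S[0..q)$. These numbers say how much rarer the text on each side of $q$ becomes at this level.

\begin{lemma}\label{lem:cells}
$C_h=\Oh{\sum_q\left(J_h(q)^2+\log E_h(q)+D_h^+(q)+D_h^-(q)\right)}$.
\end{lemma}

\begin{proof}
A context starting with $\bos$ has only one row. Exit cells with $c\ge\min(\nu^-(v),\nu^+(v))$ lie along a single strip, and so do the entry cells with $e=0$. These cases give $\Oh{\nu^-(v)+\nu^+(v)}$ cells for each $v$, and $\Oh{W_h}$ in all. We ignore them from now on.

\smallskip\noindent\emph{Incidences.}
An \emph{exit incidence} is a post $q$ and an old stop $r$ such that the context at $r$ is a $4$-gram, the move at $r$ is not a loop, and $q$ lies in the trail or the move at $r$. It is \emph{forward} if $S[q+1..r)$ contains an old block, and \emph{backward} otherwise. In the backward case $q$ lies in the move and, since $q$ is in at most three blocks, the first block of the context ends at or before $q$.

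An \emph{entry incidence} is a post $q$ and the first stop $r$ of a maximal sequence of $e\ge1$ loops, such that $q$ touches their run or lies in the trail at $r$. It is \emph{inner} if $q$ touches the run, and \emph{forward} otherwise.

A post has $\Oh{J_h(q)}$ forward incidences and $\Oh{1}$ others. We give each incidence a string $u$ and a label, and in three cases a longer string $\hat u$.
\begin{itemize}
\item Forward exit: $u=S[q+1..r)$. The label is the string that the move adds, and $\hat u$ is $u$ followed by the label. A reference gives its weight to the string between its end and the next stop.
\item Forward entry: $u=S[q+1..r)$. The label is $e$, and $\hat u$ extends $u$ through the first character after the run. A reference gives its weight to the number of loops that follow its end.
\item Inner entry: $u$ is the context and the label is $e$. A reference gives a $1/e^2$ fraction of its weight to each label $e$.
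\item Backward exit: $u$ runs from the start of the context up to but excluding $q$. The label is the part $\alpha$ of the trail before the context, and $\hat u=\alpha u$. A reference $B$ gives its weight to each $\alpha$ immediately before it such that $\alpha B$ starts with $\bos$, or starts with a new block and has at most four new blocks.
\end{itemize}
In the last case a reference serves at most five labels. The first block $B$ of the context serves the incidence's own label, because at most three of the trail's new blocks end after $B$. We apply Lemma~\ref{lem:density} to each of the four kinds, using the mirror image for the last.

\smallskip\noindent\emph{Exit cells.}
Take a point $(x',y)$ in a cell of side $c$ of a context $v$. Let $a$ be the shortest suffix of $x'$ with $\nu^-(a)\le c$, or $x'$ if there is none. Let $b$ be the shortest prefix of $y$ with $\nu^+(b)\le c$, or $y$ if there is none. Both contain $v$.

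If $b$ is a prefix of the loop of $v$, then it is the shortest prefix of that loop with $\nu^+(b)\le c$. Such points lie in $\Oh{1}$ strips of columns, so they give $\Oh{\nu^-(v)/c}$ cells, and $\Oh{W_h}$ over all $v$ and $c$.

Otherwise, overlap $a$ and $b$ on $v$ and take an occurrence of the resulting string that contains a post $q$. Let $r$ be the stop where $v$ ends in it. No trail is a proper suffix of another, so the trail at $r$ ends with $a$. By (P2), the move at $r$ starts with $b$, so it is not the loop. Thus $(q,r)$ is an exit incidence, and its point is within $c$ of ours in both coordinates.

If this incidence is forward, then $u$ is a proper suffix of $a$, so $\nu^-(u)>c$. Its cell is determined by its strip of rows and its label. If it is backward, then $u$ is a proper prefix of $b$, so $\nu^+(u)>c$. Its cell is determined by its strip of columns and its label. Either way, our cell is one of the nine around a cell that Lemma~\ref{lem:density} counts.

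\smallskip\noindent\emph{Entry cells.}
Take a head $x$ in an entry cell with $e\ge1$. It contains the character before the run. Let $a$ be the shortest suffix of $x$ that contains this character and has $\nu^-(a)\le c$, or $x$ if there is none. Extend $a$ through the first character after the run, and take an occurrence that contains a post.

This gives an entry incidence with the same $v$ and $e$, whose row is within $c$ of that of $x$. If it is inner, then $\nu^-(u)=\nu^-(v)>c$. If it is forward, then $u$ is a proper suffix of $a$ that contains the character before the run, so again $\nu^-(u)>c$. Our cell is thus one of the three around a cell that Lemma~\ref{lem:density} counts.

It remains to bound $\sum(1+\log(N/M))$. An inner incidence has $N/M=e^2\le E_h(q)^2$, so consider the other three kinds.

\smallskip\noindent\emph{Lower bounds on $M$.}
We show that every post whose window contains $\hat u$ contributes to $M$.

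For a forward entry incidence, every occurrence of $\hat u$ shows the start of the run, the same context and exactly $e$ loops. The last block of $u$ therefore has weight at least $1$ and gives it to the label. So $M\ge f_h(\hat u)$.

For a forward exit incidence, let $B$ be the last block of $u$. In every occurrence of $\hat u$, the next stop after $B$ is at the end of $\hat u$. We apply Lemma~\ref{lem:shift} to $\hat u$ and $B$. Case (ii) would make the move at $r$ a loop, so (i) holds and $M=\Omega(f_h(\hat u))$.

For a backward incidence, let $B$ be the first block of $u$. At most three blocks follow it in $\hat u$, since $u$ is a proper prefix of a move. In case (ii) of Lemma~\ref{lem:shift}, a run with exponent at least $d$ reaches up to $q$, so $d\le E_h(q)$. In both cases $M=\Omega(f_h(\hat u)/E_h(q)^2)$.

\smallskip\noindent\emph{Upper bounds on $N$.}
Fix one of the three kinds and number each post's incidences of that kind. Let $Q_i$ be the set of posts with an $i$th incidence, and apply Lemma~\ref{lem:compare} to the corresponding strings $u$. In the forward cases, an occurrence of $u$ ending at the stop of an incidence of $q_1$ is a suffix of the trail there. In the backward case, an occurrence of $u$ starting with the context of an incidence of $q_1$ is a prefix of the move there, by (P2). Either way it lies in the window of $q_1$, so $\own(q)\le f_h(u)$. Hence
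\[
\sum\log\frac{N}{f_h(u)}\le\sum_i|Q_i|\log\frac{3W_h}{|Q_i|}\le\sum_i\left(2|Q_i|\log i+\Oh{\frac{W_h}{i^2}}\right)=\Oh{\sum_qJ_h(q)^2}.
\]

\smallskip\noindent\emph{Adding up.}
We are left with the terms $\log(f_h(u)/f_h(\hat u))$. For the forward incidences of one kind of a post $q$, all the strings $u$ and $\hat u$ start at $q+1$, and each $\hat u$ ends no later than the next $u$. Every $u$ contains an old block, so it extends $F_h^1(q)$. Every $\hat u$ lies in a new move, so it is a prefix of $F_{h+1}^6(q)$. These terms therefore sum to at most $D_h^+(q)$. In the same way, each of the $\Oh{1}$ backward incidences of $q$ contributes at most $D_h^-(q)$.
\end{proof}

The numbers $D_h^+$ almost telescope. The only obstacle is that $f_h$ changes with $h$, and Lemma~\ref{lem:compare} bounds the effect of that.

\begin{theorem}\label{thm:extract}
Let $s$ be a string of length $n$ with an attractor $\Gamma$ of size $\gamma$. We can store $s$ in $\Oh{\gamma}$ words such that any fragment of length $\ell$ that contains a position of $\Gamma$ can be extracted in $\Oh{\ell\polylog n}$ time. The data structure can be built from $s$ and $\Gamma$ in expected polynomial time.
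\end{theorem}

\begin{proof}
The time bound follows from Lemmas~\ref{lem:time} and~\ref{lem:level}. For the space, let $Q$ be the set of posts that do not end a piece. The others have $D_h^+=0$. For $1\le j\le6$ put
\[
A_h^j=\sum_{q\in Q}\log f_h(F_h^j(q))\qquad\text{and}\qquad B_h^j=\sum_{q\in Q}\log f_h(F_{h+1}^j(q))\,.
\]
All these sums lie between $0$ and $t\log t$, and $\sum_qD_h^+(q)=A_h^1-B_h^6$.

We claim that $A_{h+1}^j\le B_h^j+\Oh{t+W_{h+1}}$. Let $u(q)=F_{h+1}^j(q)$. It has at most six blocks of level $h+1$ and ends with one of them or with $\eos$. So $f_{h+1}(u(q))=\Oh{\nu^-(u(q))}$ for the weights of level $h+1$. This is immediate for $\eos$, and otherwise it follows from Lemma~\ref{lem:shift}, whose case (ii) is impossible. An occurrence of $u(q)$ that ends where $u(q_1)$ ends has too few blocks to leave the window of $q_1$ at level $h$. So $\own(q)\le f_h(u(q))$, and Lemma~\ref{lem:compare} at level $h+1$ proves the claim.

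By Lemma~\ref{lem:blocks}, $F_h^6(q)$ is a prefix of $F_{h+1}^3(q)$ and $F_h^3(q)$ is a prefix of $F_{h+1}^1(q)$. Hence $B_h^3\le A_h^6$ and $B_h^1\le A_h^3$. Writing $\lesssim$ for a use of the claim, we get
\[
A_{h+3}^1\lesssim B_{h+2}^1\le A_{h+2}^3\lesssim B_{h+1}^3\le A_{h+1}^6\lesssim B_h^6\,.
\]
Therefore
\[
\sum_{h<H}\sum_qD_h^+(q)\le\sum_{h<H}\left(A_h^1-A_{h+3}^1\right)+\Oh{\sum_{h\le H+2}(t+W_h)}\le3t\log t+\Oh{\sum_{h\le H+2}(t+W_h)}.
\]
The same argument, with starts in place of ends, bounds the sum of the $D_h^-(q)$. Together with Lemmas~\ref{lem:level}, \ref{lem:J}, \ref{lem:E} and~\ref{lem:cells}, this shows that the expected total size is $\Oh{t\log n}$ bits.

The pieces have total length $\Oh{n^2}$, so we can build everything explicitly in polynomial time. We repeat the random choices until the size is at most twice this bound and the tables of Lemma~\ref{lem:invert} cover all their points.
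\end{proof}

Any superset of an attractor is an attractor, so a further bookmark anywhere in $s$ costs $\Oh{1}$ words.

\section{Indexed approximate pattern matching}\label{sec:search}

Suppose we are given a pattern $p$ of length $m$ and an edit distance $k<m$. A \emph{match} is a fragment of $s$ within edit distance $k$ of $p$, and $\occ$ is the number of matches. We may assume $m\le n+k$. Let $L$ be the power of two with $m+k\le L<2(m+k)$.

A \emph{region} is a fragment $s[iL..(i+2)L)$, cut off at the end of $s$, that contains a position of $\Gamma$. There are at most $2\gamma$ regions. Every match containing a position of $\Gamma$ lies in a region, and no match lies in more than two. To \emph{scan} a region, we extract it with Theorem~\ref{thm:extract} and run Landau and Vishkin's diagonal method~\cite{LV} from each starting position. This lists its matches in $\Oh{m(k+1)^2\polylog n}$ time.

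If $k>\log n$ or $\gamma<\log n$, then scanning all the regions takes $m\log^{\Oh{k+1}}n$ time, so we assume neither holds. Our goal is to scan only the regions that contain a match.

\paragraph{Marks.}
We first mark a few positions in $p$ and in each region, so that some match aligns two marks. Let $\tau=\lfloor L/(16(k+1))\rfloor$. If $\tau=0$, we mark every position, including the ends. Otherwise $m\ge4\tau(k+1)$, and we cut $k+1$ disjoint \emph{chunks} of length $4\tau$ from $p$. A \emph{factor} is a fragment of length $3\tau$, and it is \emph{periodic} if it has a period at most $\tau$. Two aperiodic factors that start at most $\tau$ apart are different strings.

We fix a Karp--Rabin fingerprint~\cite{KRb} that has no collisions among substrings of $s$ of equal length. We sample fingerprints with probability $\min(1,\Theta(\log n)/\tau)$, using a $\Theta(\log n)$-wise independent hash function of $\Oh{\log n}$ words. By the Chernoff bounds for limited independence~\cite{SSS}, we can fix this function so that the following holds for every $\tau$. Among any $\tau+1$ consecutive factors of $s$, $\Oh{\log n}$ aperiodic ones are sampled, and at least one is sampled if they are all aperiodic. In a region we mark the start of every sampled aperiodic factor. In $p$ we mark the start of the first such factor in each chunk.

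Now let $S$ be $p$ or a region. A \emph{seed} is a multiple $i$ of $\tau$ such that $S[i..i+2\tau)$ has smallest period $\pi\le\tau$. Let $\phi$ be a position in this fragment where the least rotation of its period starts. For this seed, a position $j$ is a \emph{break} if $j+\pi\ge|S|$ or $S[j]\ne S[j+\pi]$. Put $\Delta=(k+1)\pi$.

Going right from the seed, we select the first break, then the first break at least $\Delta$ further on, and so on, up to $k+1$ breaks. We do the same going left. We mark every position that is within $3\Delta$ of a selected break or an end of $S$ and is congruent modulo $\pi$ to one of $\phi-k,\dots,\phi+k$.

There are $\Oh{k+1}$ seeds, so each string has $\polylog n$ marks. They can be computed in $\Oh{m\polylog n}$ time, since the periodic factors are those inside the maximal periodic extensions of the seeds.

\begin{lemma}\label{lem:marks}
If a region $R$ contains a match, then some alignment of cost at most $k$ between $p$ and a fragment of $R$ passes through a pair $(x,y)$, where $x$ is a mark of $p$ and $y$ is a mark of $R$.
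\end{lemma}

\begin{proof}
Assume $\tau\ge1$. Take a match $R[i..j)$ with $i$ as large as possible, and view an optimal alignment as a path of steps from $(0,i)$ to $(m,j)$. Some chunk is free of edits. If all its factors are aperiodic, then one of them is sampled, and the first such factor gives the pair.

Otherwise a periodic factor, with smallest period $\pi$, is matched exactly starting at some point $(x_0,y_0)$. Both strings have a seed within its first $\tau$ positions. By the periodicity lemma both seeds have smallest period $\pi$, and their phases satisfy $\phi_R-\phi_p\equiv y_0-x_0\pmod\pi$.

Call a point of the path \emph{calm} if the next $\pi$ steps are exact matches. The calm points cut the path into an initial segment, inner segments and a final segment. Each has at most $\Delta$ steps. An inner segment either contains an edit or is a single step that begins $\pi+1$ exact matches. In the latter case it contains a break of $p$ if and only if it contains a break of $R$. Call a segment \emph{blocked} if it contains a break of $R$ and either contains a break of $p$ or is not inner.

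Suppose no segment is blocked, and consider a segment from $(x,y)$ to $(x_1,y_1)$. If it has no break of $R$, then $R[y+\pi..y_1+\pi)=R[y..y_1)$. Otherwise it is inner and $p[x..x_1)=p[x+\pi..x_1+\pi)$. As both its ends are calm, the path from $(x+\pi,y+\pi)$ to $(x_1+\pi,y_1+\pi)$ has the same cost as the segment. In both cases $p[x..x_1)$ aligns with $R[y+\pi..y_1+\pi)$ at no greater cost. So $R[i+\pi..j+\pi)$ is a match, contrary to the choice of $i$.

Hence some segment is blocked. The first $2\tau$ steps of the periodic factor contain both seeds and no breaks. Take the blocked segment nearest to these steps on one side. The segments in between are not blocked, so those with breaks contain edits. In either string, the breaks from the seed through the blocked segment therefore lie in at most $k+1$ segments. Selected breaks on one side lie in different segments, so every break in the blocked segment is within $\Delta$ of a selected one. If the blocked segment is not inner, then it lies within $\Delta$ of an end of $p$.

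One end of this segment is calm. Fewer than $\pi$ steps after it there is a point $(x,y)$ with $x\equiv\phi_p\pmod\pi$. Since $y-x$ differs from $y_0-x_0$ by at most $k$, both $x$ and $y$ are marks.
\end{proof}

\paragraph{The search tree.}
Fix $k$ and $L$. An \emph{item} is a region $R$ with one of its marks $y$. Its right string is $R[y..|R|)$ and its left string is the reverse of $R[0..y)$, both padded with infinitely many copies of a new character. We number the items by a position of $\Gamma$, one of its two regions and the index of a mark, leaving a number unused unless that position is the first of $\Gamma$ in the region. There are $N=\gamma\polylog n$ numbers, and we can compute an item from its number in $\Oh{L\polylog n}$ time.

Let $d(a,w)$ be the least edit distance between $a$ and a prefix of $w$. For a mark $x$ of $p$, an item is a \emph{hit} if the value of $d$ for $p[x..m)$ and its right string, plus the value for the reverse of $p[0..x)$ and its left string, is at most $k$. The region of a hit contains a match. By Lemma~\ref{lem:marks}, every region that contains a match has a hit for some $x$.

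We find the hits with a binary errata tree, similar to that of~\cite{BBM}. Each node has a set of items, a current string for each, a stage ($1$ or $2$) and a count $c\le k$ of modifications. The root has all the items with their right strings, stage $1$ and $c=0$. A node with at most $B$ items is a leaf, where $B$ is a parameter.

Any other node has a \emph{pivot} $u$, its median current string, with ties broken by item number. It has these children.
\begin{itemize}
\item The lower and upper halves of its items, unmodified.
\item If $c<k$, four modified copies of each half, with count $c+1$. Let $\lambda$ be the length of the longest common prefix of a string $w$ and $u$. The copies respectively delete $w[\lambda]$, replace it by $u[\lambda]$, insert $u[\lambda]$ before it, and replace it by a new character $\#_{c+1}$. If $w=u$, it is left unchanged.
\item In stage $1$, a child in stage $2$ with the same items and their left strings.
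\end{itemize}
A path from the root has $\Oh{\log n}$ halvings, at most $k$ modifications and one change of stage. So each item belongs to at most $\Lambda=\log^{\Oh{k+1}}n$ nodes, and there are at most $N\Lambda/B$ internal nodes. For each we store pointers to its children and $\Oh{k+1}$ words describing its pivot.

We do not store the items in the leaves. Instead, consider the function that maps an item and an index $i\le\Lambda$ to the $i$th leaf containing that item, and maps unused arguments to themselves. We can evaluate it in $L\log^{\Oh{k+1}}n$ time by descending the tree, and each value has at most $B+1$ preimages. We apply Lemma~\ref{lem:invert} to it. For suitable $B,\theta=\log^{\Oh{k+1}}n$ with $B\ge\Lambda$, the tree and the tables take $\Oh{\gamma/\log^2n}$ words, and we can list any leaf in $L\log^{\Oh{k+1}}n$ time. If $N\le B$, we store nothing and test all the items. The trees for all $k\le\log n$ and all $L$ take $\Oh{\gamma}$ words together, including a directory of those that are stored.

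\begin{lemma}\label{lem:tree}
Given a mark of $p$, we can find a hit, or report that there is none, in $m\log^{\Oh{k+1}}n$ time. We can list all the hits in that much time per hit.
\end{lemma}

\begin{proof}
A call has a node, a string $a$ and a budget $\kappa$. The first has the root, $p[x..m)$ and $k$. Whenever we reach a leaf, we list its items and test them directly.

A call first does a range search through the unmodified halves. This covers the items whose current strings start with $a$ by $\Oh{\log n}$ nodes containing only such items, and at most two further leaves. In stage $1$ we continue in those nodes' stage-$2$ children, with the reverse of $p[0..x)$ and budget $\kappa$. In stage $2$ we report all their items.

If $\kappa>0$, the call also follows $a$ through the unmodified halves down to a leaf. At each node on the way, with pivot $u$, let $i$ be the length of the longest common prefix of $a$ and $u$. We make up to seven calls with budget $\kappa-1$ on the half that $a$ does not enter.
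\begin{itemize}
\item Three use $a$ and the first three modified copies.
\item Three use the unmodified half, after deleting $a[i]$, replacing it by $u[i]$, or inserting $u[i]$ before it.
\item One uses the fourth copy, after replacing $a[i]$ by $\#_{c+1}$.
\end{itemize}
We omit the last four if $i=|a|$. The search reaches $\log^{\Oh{k+1}}n$ nodes apart from those that it reports.

To see that every hit is found, let $w$ be a string in that half with $d(a,w)>0$. The pivot lies between $a$ and $w$, so they first differ at position $\min(i,\lambda)$. Some optimal alignment matches their common prefix and then substitutes a character, deletes one from $a$, or deletes one from $w$. If $\lambda<i$, then $u[\lambda]=a[\lambda]$ and one of the first three calls performs this edit. If $i<\lambda$, then $u[i]=w[i]$ and one of the next three does. If $i=\lambda$, the last call performs the substitution and two others perform the deletions. So some call decreases $d$ by one, and the claim follows by induction.

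Conversely, no call decreases $d$ by more than one. This is clear for a single edit. In the last call, $\#_{c+1}$ occurs at most once in each string. Restoring the original characters costs at most one if these two occurrences are aligned, and nothing otherwise. So every item reported without a test is a hit. Every leaf below a reported node thus contains a hit, which gives the time bounds.
\end{proof}

We run this search for each mark of $p$ and scan the regions of the hits. At most $2\min(\occ,\gamma)$ regions contain a match, and each has $\polylog n$ items. This gives our main result on searching.

\begin{theorem}\label{thm:search}
Let $s$ be a string of length $n$ with an attractor $\Gamma$ of size $\gamma$. We can store $s$ in $\Oh{\gamma}$ words such that, given a pattern $p$ of length $m$ and an edit distance $k<m$, we can find a match or report that there is none in $m\log^{\Oh{k+1}}n$ time. We can list all the matches that contain a position of $\Gamma$, and hence every distinct matching substring, in $m\,(1+\min(\occ,\gamma))\log^{\Oh{k+1}}n$ time.
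\end{theorem}

This index can also be built in expected polynomial time, because we build a tree only when $\Lambda\le B<N$ and every random choice can be checked by brute force.

To report the remaining matches we use the copies in a parse, as in~\cite{KU,GGHP}. A \emph{bidirectional macro scheme}~\cite{SS} cuts $s$ into phrases, each of which is an explicit character or a copy of a source elsewhere in $s$. Following the copies from any position must eventually lead to an explicit character. The LZ77 parse is such a scheme, with or without self-reference.

\begin{theorem}\label{thm:all}
Let $s$ be a string of length $n$ with a bidirectional macro scheme of $b$ phrases, such as its LZ77 parse. We can store $s$ in $\Oh{b}$ words such that, given a pattern $p$ of length $m$ and an edit distance $k<m$, we can report all $\occ$ matches in
\[
m\,(1+\min(\occ,b))\log^{\Oh{k+1}}n+\Oh{\occ\log n}
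\]
time. The same structure also reports them in $\Oh{bm(k+1)^2\polylog n+\occ\log n}$ time.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the set of first positions of the phrases. A fragment with no position of $\Gamma$ lies inside a copied phrase, so we can replace it by the corresponding fragment of the source. Repeating this ends at a fragment that contains a position of $\Gamma$. So $\Gamma$ is an attractor, and we find the matches that contain its positions with Theorem~\ref{thm:search} or by scanning all the regions.

We store the sources in a priority search tree~\cite{McC}. For each match found, we list the sources that contain it, in $\Oh{\log n}$ time plus constant time per source. We report and process each copy that avoids the first position of its phrase. This reaches every remaining match. A match lies within at most one phrase, so it is generated as a copy at most once.
\end{proof}

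\section{Conclusions}\label{sec:conclusions}

We have shown that a repetitive string can be searched, with errors, in space proportional to any of its attractors. The main step was to store bookmarks in a constant number of words each while keeping extraction nearly linear. In particular, the extra logarithmic factor of block graphs and grammars is not needed to search an LZ77-compressed text.

Our search pays for one extraction in each region that contains a match, and we would like to remove that factor of $m$. We also do not know how to report or count all the matches quickly in $\Oh{\gamma}$ words when no macro scheme is that small. Finally, it would be useful to build the structure in compressed time, and to replace function inversion by something practical.

\end{document}
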